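\documentclass[a4paper,11pt]{amsart}
\usepackage[hmargin=2.7cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\def\Q{\mathbb{Q}} \def\Z{\mathbb{Z}} \def\F{\mathbb{F}} \def\T{\mathbb{T}}
\def\Qp{\mathbb{Q}_p} \def\Zp{\mathbb{Z}_p} \def\bZp{\overline{\mathbb{Z}}_p}
\def\bE{\overline{E}} \def\GQp{G_{\Qp}} \def\O{\mathcal{O}}
\def\cE{\mathcal{E}} \def\cG{\mathcal{G}} \def\cM{\mathcal{M}}
\def\m{\mathfrak{m}} \def\z{\mathfrak{z}} \def\e{\mathbf{e}}
\def\rbar{\bar r} \def\rhobar{\bar\rho}
\DeclareMathOperator{\GL}{GL} \DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext} \DeclareMathOperator{\Ind}{Ind}
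\DeclareMathOperator{\WD}{WD} \DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\St}{St} \DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frob}{Frob} \DeclareMathOperator{\ad}{ad}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title[Integral automorphy of deformation rings]{Integral automorphy of 2-dimensional potentially semi-stable deformation rings of $\GQp$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Using Kirillov models and a vanishing theorem on modular curves, we prove for $p>2$ that every 2-dimensional potentially semi-stable or potentially crystalline deformation ring of $\GQp$ with distinct Hodge--Tate weights is Cohen--Macaulay once the Hecke operators at $p$ are adjoined to it. There is no hypothesis on the residual representation, the inertial type or the size of the weights. For a fixed supercuspidal Weil--Deligne representation nothing has to be adjoined. It follows that the Fontaine--Mazur theorem of Kisin and Tung is the generic fibre of an integral $R=\T$ theorem, with no local restriction at $p$.
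\end{abstract}

\maketitle

\section*{Introduction}
Fix an odd prime $p$ and a large finite extension $E/\Qp$, with integers $\O$, uniformizer $\varpi$ and residue field $\F$. To a continuous $\rbar:\GQp\to\GL_2(\F)$, two distinct Hodge--Tate weights, an inertial type $\tau$ and a determinant, Kisin \cite{Kis08} attaches a potentially semi-stable and a potentially crystalline framed deformation ring. Let $R(\sigma)$ be either of them. Completing work of Kisin \cite{Kis09b}, Pa\v sk\=unas and Hu--Tan, Tung \cite{Tun} showed that all components of $R(\sigma)[1/p]$ are automorphic. This yields the Breuil--M\'ezard conjecture, which describes $R(\sigma)/\varpi$ at its generic points. It also yields the Fontaine--Mazur conjecture under the Taylor--Wiles hypothesis, which describes the characteristic zero points of a global deformation ring. Later work, such as \cite{Tun2,Pan,Tho}, relaxes the hypotheses on $p$ and on the residual image, and again concerns points of characteristic zero.

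Our aim is to determine the global deformation ring itself, in the generality of \cite{Tun}, so that deformations with torsion coefficients are automorphic as well. For this one needs the local rings to be Cohen--Macaulay \cite{Sno,HP}. The ring $R(\sigma)$ does not always have this property: it fails for the crystalline ring of weight $p$ when $\rbar$ is unramified; see \cite{San} and \cite[\S 1.1]{Bao}. We show that adjoining the Hecke operators at $p$ always repairs the failure. Let $R^+(\sigma)\subset R(\sigma)[1/p]$ be the finite $R(\sigma)$-algebra generated by the trace of Frobenius if $\tau$ is scalar, by the two eigenvalues of Frobenius if $\tau$ is a non-scalar principal series type, and by the idempotents separating the (at most two) possible Weil--Deligne representations if $\tau$ is supercuspidal.

\begin{thmA}
Let $p>2$. Let $\rbar$, $\tau$ and the distinct Hodge--Tate weights be arbitrary.
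\begin{enumerate}
\item The ring $R^+(\sigma)$ is Cohen--Macaulay.
\item If $\tau$ is supercuspidal, the reduced $\O$-flat quotient of $R(\sigma)$ on which the Weil--Deligne representation is fixed is Cohen--Macaulay.
\item If $\tau$ is scalar and $\rbar$ is not a twist of an unramified representation, the potentially semi-stable ring is itself Cohen--Macaulay.
\end{enumerate}
\end{thmA}

The global consequence has the same hypotheses as the main theorem of \cite{Tun}. Theorem \ref{thm:global} extends it to totally real fields in which $p$ splits completely.

\begin{thmB}
Let $p>2$, let $S\ni p$ be a finite set of primes, and let $\rhobar:G_{\Q,S}\to\GL_2(\F)$ be odd with $\rhobar|_{G_{\Q(\zeta_p)}}$ absolutely irreducible. Let $R$ be the universal ring for deformations of $\rhobar$ with a fixed determinant whose restriction to $\GQp$ is a point of $R(\sigma)$. Let $\T^+$ be the Hecke algebra of the corresponding cuspidal eigenforms, including the above operators at $p$. Then
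\[
R\otimes_{R(\sigma)}R^+(\sigma)\xrightarrow{\ \sim\ }\T^+ .
\]
For the rings in (2) and (3) of Theorem A, the same holds with no operator at $p$ on either side.
\end{thmB}

The closest earlier results are the following. Hu and Pa\v sk\=unas \cite{HP} used the $p$-adic Langlands correspondence to prove that $R(\sigma)$ is Cohen--Macaulay for non-scalar principal series types, when $\rbar$ has scalar endomorphisms (with an exception for $p=3$) and for some split $\rbar$. They point out that their method fails for Steinberg and supercuspidal types. The crystalline case of Theorem A(1) is due to Emerton and Bao \cite{Bao} when $\rbar$ is semisimple, is a generic extension, or has a suitable globalization to $\Q$. Both papers also treat the crystalline ring itself in a bounded range of weights. We do not decide when $R(\sigma)$ itself is Cohen--Macaulay outside (2) and (3), and we do not treat $p=2$. The theorem of \cite{Tun} is an input to our proof.

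We start from Emerton's idea, explained in \cite{Bao}: patch the coherent cohomology of modular curves as in \cite{CG}, and use $q$-expansions to see that the patched module is cyclic. With level at $p$, the difficulty is that the lattice of forms with integral $q$-expansion is not obviously free over the diamond operators. We overcome this in two steps. First, any lattice $\Theta$ in a type defines a vector bundle on the modular curve of level prime to $p$. Its sections are the forms whose Fourier coefficients are integral on the unipotent eigenvectors of $\Theta$. Outside finitely many points it is a quotient of a sheaf without $H^1$ coming from level $\Gamma(p^n)$, so it has no $H^1$ either, and this gives the freeness. Second, a computation in the Kirillov model finds a $\Theta$ for which these coefficients span exactly the required Hecke algebra. Only semisimple $\rbar$ have to be globalized, because a graded model of the deformation ring carries the result to all $\rbar$.

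In \S\ref{sec:rings} we define $R^+(\sigma)$ and construct the graded model. The lattices $\Theta$ are found in \S\ref{sec:types}. The vanishing theorem and the patching argument occupy \S\ref{sec:patched}, and the theorems are deduced in \S\ref{sec:main}.

\section*{Notation}
\begin{itemize}
\item We enlarge $E$ when convenient, which does not affect our statements. We fix an isomorphism $\bE\cong\mathbb{C}$.
\item The cyclotomic character $\varepsilon$ has Hodge--Tate weight $1$. Frobenius elements are arithmetic, and $\Phi\in W_{\Qp}$ is one which acts trivially on $\mu_{p^\infty}$. It corresponds to $p$ under class field theory. The functor $\WD$ is covariant, with $\WD(\varepsilon)(\Phi)=p$.
\item $G=\GL_2(\Qp)$ and $K=\GL_2(\Zp)$, with principal congruence subgroups $K_n$. The upper Borel and Iwahori subgroups are $B$ and $I$.
\item $n(b)=\sm1b01$, $n^-(b)=\sm10b1$, $h(t)=\sm t001$, $w=\sm0110$, $\Pi=\sm01p0$ and $N_0=n(\Zp)$.
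\item $\e$ is the character of the finite adeles $\mathbb{A}_f$ which is trivial on $\hat\Z$ and equals $\exp(-2\pi ib)$ for $b\in\Q$. If $N_0$ acts on $V$ and $r\in\Qp$, then $V[r]$ is the submodule on which $n(b)$ acts by $\e(rb)$.
\item Induction is unnormalized, and the local Langlands correspondence sends $\Ind_B^G(\xi_1\otimes\xi_2)$ to $\xi_1|\cdot|^{-1}\oplus\xi_2$.
\end{itemize}

\section{Potentially semi-stable deformation rings}\label{sec:rings}
Fix $\rbar$ and a $p$-adic Hodge type $(\lambda,\tau,\psi)$ as in \cite[\S1]{Tun}, so that our lifts have Hodge--Tate weights $\lambda$, inertial type $\tau$ and determinant $\psi\varepsilon$. Let $\sigma$ be one of Henniart's smooth $K$-types $\sigma(\tau)$ and $\sigma^{cr}(\tau)$ \cite[Appendix]{BM}. Let $R(\sigma)$ be the potentially semi-stable, respectively potentially crystalline, framed deformation ring. We assume that it is non-zero. It is reduced, $\O$-flat and equidimensional of dimension $5$.

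After a twist, we may and do assume that $\lambda=(k-1,0)$ with $k\ge2$, and that $\tau$ is trivial if it is scalar. Put $d=\WD(\psi\varepsilon)(\Phi)\in p^{k-1}\O^\times$. We define a ring $\z$ of functions of a Weil--Deligne representation $D$ with inertial type $\tau$ and determinant $\WD(\psi\varepsilon)$. There are four cases.
\begin{enumerate}
\item[(i)] $\tau$ is trivial, so $\sigma$ is trivial or the Steinberg representation $\St$ of $\GL_2(\F_p)$. Put $\z=\O[a]$, where $a=\tr D(\Phi)$.
\item[(ii)] $\tau$ is a sum of two distinct characters which extend to $W_{\Qp}$. Put $\z=\O[\alpha,\beta]$, where $\alpha,\beta$ are the eigenvalues of $\Phi$ on the two isotypic lines. Thus $\alpha\beta=d$.
\item[(iii)] $\tau$ is a sum of two characters which do not extend to $W_{\Qp}$. There is only one $D$. Put $\z=\O$.
\item[(iv)] $\tau$ is irreducible. There are two $D$, which differ by the unramified quadratic twist. Put $\z=\O\times\O$.
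\end{enumerate}
For $g\in W_{\Qp}$, the function $r\mapsto\tr\WD(r)(g)$ is given by an element of $R(\sigma)[1/p]$; see \cite[Theorem 2.5.5]{Kis08} and \cite[\S4]{CEG}. We thus get a map $\z\to R(\sigma)[1/p]$. By weak admissibility its image takes integral values at all closed points, so it is integral over $R(\sigma)$ by \cite[Proposition 7.3.6]{dJ}.

\begin{definition}
$R^+(\sigma)$ is the finite $R(\sigma)$-subalgebra of $R(\sigma)[1/p]$ generated by $\z$.
\end{definition}

In case (iii) we have $R^+(\sigma)=R(\sigma)$. In case (iv) we have $R^+(\sigma)=R_+\times R_-$, where $R_\pm$ are the quotients of $R(\sigma)$ attached to the two choices of $D$, as in \cite{Roz}. So Theorem A takes the following form.

\begin{thm}\label{thm:local}
\begin{enumerate}
\item $R^+(\sigma)$ is Cohen--Macaulay.
\item $R(\sigma)$ is Cohen--Macaulay in case (iii), and $R_\pm$ are Cohen--Macaulay in case (iv).
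\item $R(\St)$ is Cohen--Macaulay if $\rbar$ is ramified.
\end{enumerate}
\end{thm}

\begin{rmk}
The modules $R^+(\sigma)/\varpi$ and $R(\sigma)/\varpi$ have the same cycle, which is computed in \cite[Theorem 1.2]{Tun}. By Theorem \ref{thm:local}, the first has no embedded components. Moreover, for any system of parameters $x_1,\dots,x_4$ of $R(\sigma)/\varpi$, the multiplicity of the Breuil--M\'ezard cycle with respect to the $x_i$ is the actual length of $R^+(\sigma)/(\varpi,x_1,\dots,x_4)$.
\end{rmk}

The next lemma will reduce us to semisimple $\rbar$. It is an elementary form of the algebraization in \cite{WE}. For generic $\rbar$, another reduction is given in \cite{Bao}.

\begin{lemma}\label{lem:graded}
Suppose that $\rbar$ is upper triangular with diagonal part $\rbar_0$, and let $g_1,\dots,g_s$ generate $\GQp$ topologically. There are a $\Z$-graded noetherian $\O$-algebra $A$, a finite graded $A$-algebra $A^+\subset A[1/p]$, and maximal ideals $x_0,x$ of $A$, with the following properties.
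\begin{enumerate}
\item The completions of $A\subset A^+$ at $x_0$ and at $x$ are the rings $R(\sigma)\subset R^+(\sigma)$ for $\rbar_0$ and for $\rbar$. The matrix entries of the $g_i$ in both universal lifts come from the same homogeneous elements of $A$, the diagonal ones having degree $0$.
\item A finite graded $A$-module which is zero, resp.\ Cohen--Macaulay, at $x_0$ is so at $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P$ be the polynomial ring over $\O$ in the entries of $s$ matrices of size $2$, graded by the conjugation action of $h(t)$. The tuples $(\rbar_0(g_i))$ and $(\rbar(g_i))$ define maximal ideals $x_0$ and $x$, which lie above the same maximal ideal of the degree $0$ part $P_0$. Let $\hat P_0$ be the completion there, and put $\tilde P=P\otimes_{P_0}\hat P_0$. This is an excellent graded ring with the same completions as $P$ at $x_0$ and $x$. As each $P_n$ is finite over $P_0$, every homogeneous element of $\hat P_{x_0}$ lies in $\tilde P$.

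The ring $R(\sigma)$ for $\rbar_0$ is the quotient of $\hat P_{x_0}$ by the ideal of functions vanishing on the $\bZp$-valued lifts of the given type. This set of lifts is stable under $h(\bZp^\times)$, so the ideal contains the homogeneous components of its elements. It is therefore generated by its intersection $\mathfrak{b}$ with $\tilde P$, which is graded. Put $A=\tilde P/\mathfrak{b}$. It is reduced and $\O$-flat, and has the required completion at $x_0$.

By excellence $\hat A_x$ is also reduced and $\O$-flat, so it is determined as a quotient of $\hat P_x$ by its $\bZp$-points. Let $y$ be a tuple reducing to $x$. If $t$ has small positive valuation, then $y'=h(t)yh(t)^{-1}$ reduces to $x_0$. Since $\mathfrak{b}$ is graded, $y$ kills $\mathfrak{b}$ if and only if $y'$ does. This holds if and only if $y'$, or equivalently $y$, comes from a representation of the given type. So $\hat A_x$ is the ring $R(\sigma)$ for $\rbar$.

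The elements of $\z$ are invariant under conjugation, so they lie in $A_0[1/p]$. Taking the degree $0$ part of an integral equation shows that they are integral over $A_0$. Then $A^+=A[\z]$ satisfies (1), because completion is flat.

Every proper graded ideal of $\tilde P$ lies in $x_0$. Hence a finite graded $\tilde P$-module which vanishes at $x_0$ is zero. Applying this to the modules $\Ext^i_{\tilde P}(M,\tilde P)$ gives the rest of (2), since $\tilde P$ is regular at $x_0$ and $x$.
\end{proof}

\section{Lattices in types for $\GL_2(\Qp)$}\label{sec:types}
Let $\Omega$ be the set of generic irreducible smooth $\bE$-representations of $G$ which contain $\sigma$ and whose parameter has determinant $\WD(\psi\varepsilon)$. The central element $p$ acts on them by $d/p$.

In cases (i)--(iii) put $(J,\Lambda)=(K,\sigma)$. In case (iii), the only member of $\Omega$ is compactly induced from an extension of $\sigma$ to $K\Qp^\times$. In case (iv), one member of $\Omega$ is compactly induced from a representation $\Lambda$ of the normalizer $I\Pi^{\Z}$ of $I$, the other is its unramified quadratic twist, and $\sigma=\Ind_I^K\Lambda$; see \cite[Appendix]{BM}. In that case we put $J=I$ and fix $s\in\O$ with $s^2=d/p$, which is possible because $k\geq 2$.

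For $\pi\in\Omega$ there are a non-zero $J$-map $\phi:\Lambda\to\pi$ and a non-zero functional $W$ on $\pi$ with $W\circ n(b)=\e(b)W$, each unique up to a scalar. Define
\[
c_{j,v}(\pi)=p^j\,W\big(h(p^j)\phi(v)\big)\qquad(j\in\Z,\ v\in\Lambda[p^j]).
\]

\begin{prop}\label{prop:lattice}
There are a $J$-stable lattice $\Theta\subset\Lambda$, an integer $j_0$ and $v_0\in\Theta[p^{j_0}]$ such that $c_{j_0,v_0}$ vanishes nowhere on $\Omega$, and such that the $\O$-span of the functions
\[
\tilde c_{j,v}=c_{j,v}/c_{j_0,v_0}\qquad(j\in\Z,\ v\in\Theta[p^j])
\]
is $\z$ in cases (i)--(iii) and $\O$ in case (iv). In case (iv), $\Theta$ is stable under $s^{-1}\Lambda(\Pi)$.
\end{prop}

\begin{proof}
\emph{Cases (iii) and (iv).} The $h(p^j)$ represent the double cosets of $n(\Qp)$ and the inducing subgroup in $G$. By Mackey theory and the uniqueness of $W$, the space $\bigoplus_j\Lambda[p^j]$ is a line, and $c_{j,v}\neq0$ for a generator. So any stable lattice will do. One stable under $s^{-1}\Lambda(\Pi)$ exists, since this operator is an involution.

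\emph{Case (i).} Let $\pi$ be unramified, with spherical vector $f$ such that $W(f)=1$. The numbers $H_j=p^jW(h(p^j)f)$ vanish for $j<0$, and $\sum H_jX^j=(1-aX+dX^2)^{-1}$. So $H_j\in\O[a]$ is monic of degree $j$. This settles the case of trivial $\sigma$.

Let $\sigma=\St$. Let $u\ne0$ be fixed by $I$, put $u'=wu$, and take $\Theta=\O[K]u'$. The $p+1$ translates of $u$ have sum zero, so $\Theta$ has the basis $n(b)u'$, $0\le b<p$. Hence $\Theta[p^j]$ is zero for $j<-1$, and is generated by $u_j=\sum_b\e(-p^jb)n(b)u'$ for $j\geq-1$. We have $c_{j,u_j}=p^{j+1}W(h(p^j)\phi(u'))$. For unramified $\pi$ we may take $\phi(u')=h(p)f-\frac{a}{p+1}f$. With $j_0=-1$ and $v_0=u_{-1}$, this gives
\begin{equation}\label{eq:St}
\sum_{j\ge-1}\tilde c_{j,u_j}X^{j+1}=\frac{1-\frac{p}{p+1}aX}{1-aX+dX^2}.
\end{equation}
If $\pi$ is a twist of the Steinberg representation, then $\phi(u)$ is an eigenvector of $\Pi$, so $\phi(u')$ is a multiple of $h(p)\phi(u)$. The left side of \eqref{eq:St} is then $(1-\gamma X)^{-1}$, where $\gamma$ is the $U_p$-eigenvalue of $\phi(u)$. As $a=(p+1)\gamma$ and $d=p\gamma^2$, the formula holds here too. So $\tilde c_{j,u_j}\in\O[a]$ has degree $j+1$ and unit leading coefficient.

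\emph{Case (ii).} Every $\pi\in\Omega$ is $\Ind_B^G(\xi_1\otimes\xi_2)$, with $\theta_i=\xi_i|_{\Zp^\times}$ fixed, $\alpha=p\xi_1(p)$ and $\beta=\xi_2(p)$. Let $p^c$ be the conductor of $\theta=\theta_2/\theta_1$. Restriction of functions to $K$ identifies $\pi^{K_c}$ with $\sigma$. Let $\Theta_1$ be the lattice of $\O$-valued functions.

The set $(B\cap K)\backslash K/K_c$ is a union of $N_0$-stable cells. Cell $0$ consists of the $wn(b)$ with $b\in\Z/p^c$. For $1\le i\le c$, cell $i$ consists of the $n^-(x)$ with $x\in p^i(\Z/p^c)^\times$. Let $\sigma_i$ be the space of functions supported on cell $i$. Under $N_0$, the space $\sigma_0$ is the regular representation of $\Z/p^c$, and $\sigma_c$ is trivial. For $0<i<c$, the identity
\begin{equation}\label{eq:cell}
n^-(x)n(b)=\begin{pmatrix}(1+xb)^{-1}&b\\0&1+xb\end{pmatrix}n^-\Big(\frac{x}{1+xb}\Big)
\end{equation}
shows that $n(b)$ acts on $\sigma_i$ as multiplication by $\theta(1+xb)$ when $b\in p^{c-i-1}\Zp$. So only characters of conductor exactly $p^{c-i}$ occur in $\sigma_i$. They are permuted transitively by $h(\Zp^\times)$ and their number is $\dim\sigma_i$, so each occurs once.

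Write $t=j+c$. We have shown that $\sigma[p^j]$ is zero for $t<0$, is the line $\sigma_0[p^j]$ for $t=0$, and is the sum of the lines $\sigma_0[p^j]$ and $\sigma_{\min(t,c)}[p^j]$ for $t>0$. Take $j_0=-c$ and $v_0\in\sigma_0[p^{-c}]$ with $v_0(w)=1$.

Take $W(f)=\int_{\Qp}f(wn(b))\e(-b)\,db$, as a principal value. We split the integral into $\Zp$ and the shells $p^{-i}\Zp^\times$, and use $wn(b)=\sm{-1/b}10b n^-(1/b)$. For $v\in\sigma[p^j]$ this gives
\[
c_{j,v}=\beta^j\Big(v(w)+\sum_{i\ge1}(\alpha/\beta)^iI_{i}(v)\Big),\qquad
I_{i}(v)=\theta_1(-1)\int_{\Zp^\times}\theta(y)\,v\big(n^-(p^i/y)\big)\,\e(-p^{j-i}y)\,dy .
\]
Here $I_i(v)=0$ unless $i=t$. For $i<c$ this holds because $v$ otherwise vanishes on cell $i$. For $i\geq c$ it holds because the integral is a multiple of a Gauss sum. Hence $c_{j_0,v_0}=\beta^{-c}$ and
\[
\tilde c_{j,v}=v(w)\beta^t+I_t(v)\alpha^t\qquad(t>0).
\]

We claim that $I_t(v)\O\supset\O$ if $v$ generates $\Theta_1\cap\sigma_{\min(t,c)}[p^j]$. By multiplicity one, $v$ is supported on a single $N_0$-orbit, where it takes unit values. Note also that $I_t$, being an integral over a shell which is stable under $b\mapsto b+\Zp$, transforms under $n(b)$ by $\e(p^jb)$. If $2t<c$, the orbit corresponds to one coset $y+p^t\Zp$, on which the integrand is constant. So $I_t(v)\in p^{-t}\O^\times$. If $2t\ge c$, the orbits in the cell are points by \eqref{eq:cell}. The function equal to $1$ at every $n^-(x)$ in the cell is then the sum of a unit multiple of $v$ and of eigenvectors for other characters. So $I_t(v)$ is a unit times $\int_{\Zp^\times}\theta(y)\e(-p^{-c}y)\,dy$, and the inverse of this number is a Gauss sum, which is integral. This proves the claim.

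Thus for $t>0$ the map $v\mapsto\tilde c_{j,v}$ is injective on $\sigma[p^j]$, and it sends $\Theta_1[p^j]$ onto $\O\beta^t\oplus\mathfrak{c}_t\alpha^t$ with $\mathfrak{c}_t\supset\O$. The other model $\pi\cong\Ind_B^G(\xi_2|\cdot|\otimes\xi_1|\cdot|^{-1})$ exchanges $\alpha$ and $\beta$. It gives a second lattice $\Theta_2\subset\sigma$, which we scale so that $\Theta_2[p^{-c}]=\O v_0$. Then $\Theta_2[p^j]$ is sent onto $\mathfrak{c}'_t\beta^t\oplus\O\alpha^t$ with $\mathfrak{c}'_t\supset\O$. For $\Theta=\Theta_1\cap\Theta_2$, the image of $\Theta[p^j]$ is therefore $\O\alpha^t\oplus\O\beta^t$. Since $\alpha\beta\in\O$, these modules and $\O$ together span $\O[\alpha,\beta]$.
\end{proof}

\section{Modular forms and patched modules}\label{sec:patched}

\subsection{Modular forms of a given type}
Let $N$ and $Q$ be coprime integers prime to $p$, with $Q$ squarefree. Assume that $\ell_0^2\mid N$ for an odd prime $\ell_0\not\equiv1\bmod p$. Let $\Delta$ be the maximal $p$-quotient of $(\Z/Q)^\times$. Let $H\subset(\Z/NQ)^\times$ be the product of the $p$-part of $(\Z/N)^\times$ and the prime-to-$p$ part of $(\Z/Q)^\times$. Let $K^p\subset\GL_2(\hat\Z^p)$ consist of the matrices whose bottom row lies in $\{0\}\times H$ modulo $NQ$.

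Let $X$ be the smooth proper modular curve over $\O$ of level $KK^p$, with Hodge bundle $\omega$. We use $\mu_{NQ}$-level structures, so that the Tate curve defines a cusp $\infty\in X(\O)$ with completed local ring $\O[[q]]$. The level at $\ell_0$ makes the moduli problem rigid, and $\Delta$ acts freely on $X$ by diamond operators; compare \cite[\S3]{CG}.

Let $\cM$ be the space of holomorphic modular forms of weight $k$, level $K^p$ away from $p$ and arbitrary level at $p$. We view them as functions $F(g,z)$ of $g\in\GL_2(\mathbb{A}_f)$ and $z$ in the upper half plane, with
\[
F(\gamma g,\gamma z)=\det(\gamma)^{-1}j(\gamma,z)^kF(g,z)\qquad(\gamma\in\GL_2(\Q)^+).
\]
The group $G$ and the usual double coset operators $T_\ell,S_\ell$ ($\ell\nmid pNQ$) and $U_\ell$ ($\ell\mid NQ$) act on $\cM$. Write $F(1,z)=\sum a_r(F)q^r$, where $r\in\Z[1/p]$. For forms of any level, the transformation law gives
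\begin{equation}\label{eq:fourier}
a_r(n(b)F)=\e(rb)a_r(F),\qquad a_r(h(t)F)=t^{-1}a_{rt}(F)\qquad(b\in\mathbb{A}_f,\ t\in\Q_{>0}).
\end{equation}
Here $t$ is embedded diagonally. As $h(\hat\Z^{p\times})\subset K^p$, the second formula holds on $\cM$ for $h(p)\in G$ as well.

Choose $n\geq1$ such that $K_n$ acts trivially on $\sigma$, and assume $\mu_{p^n}\subset E$. Let $f:Y\to X$ be the normalization of $X$ in the modular curve over $E$ of level $K_nK^p$. The sections of $\omega^k$ on $Y_E$ give $\Hom_J(\Lambda,\cM)$ an $E$-structure.

\begin{definition}
Let $\Theta$ be as in Proposition \ref{prop:lattice}. We let $M$ be the module of $E$-rational $F\in\Hom_J(\Lambda,\cM)$ such that $a_r(F(v))\in\O$ for all $r$ and all $v\in\Theta[r]$. In case (iv) we impose the same condition also on $F^*=\Pi^{-1}\circ F\circ\Lambda(\Pi)$.
\end{definition}

\subsection{A vanishing theorem}
The $p^n$-torsion of the Tate curve is generated by $\mu_{p^n}$ and $q^{1/p^n}$. Hence the completion of $f_*\O_Y$ at $\infty$ is induced, from $N_0K_n$ to $K$, from $\O[[q^{1/p^n}]]$.

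\begin{lemma}\label{lem:vanish}
$H^1(Y,\omega^k)=0$.
\end{lemma}

\begin{proof}
The normal surface $Y$ is Cohen--Macaulay. It is smooth over $\O$ along the cusps above $\infty$, and every irreducible component of $Y_\F$ contains such a cusp because $f$ is finite. So $Y_\F$ is reduced.

Let $\mathcal{I}$ be the ideal of the closure of all the cusps of $Y_E$, and let $\mathcal{K}$ be the dualizing sheaf of $Y/\O$. The Kodaira--Spencer map identifies $\omega^2\otimes\mathcal{I}$ with $\mathcal{K}$ on $Y_E$. At each cusp above $\infty$ it sends the canonical generator of $\omega^2$ to $dq/q=p^n\,d\log q^{1/p^n}$. After division by $p^n$ it is therefore an isomorphism in codimension one on $Y$. Both sheaves are reflexive, so $\omega^2\otimes\mathcal{I}\cong\mathcal{K}$.

Since $\O_Y/\mathcal{I}$ is $\O$-flat, $H^1(Y_\F,\omega^k)$ is dual to a space of sections of $\omega^{2-k}$ on $Y_\F$ which vanish at the cusps. Such a section is zero, because $\omega^{2-k}$ has degree at most $0$ on each component of the reduced curve $Y_\F$. We conclude by Nakayama's lemma.
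\end{proof}

\begin{prop}\label{prop:free}
$M=H^0(X,\cE)$ for a $\Delta$-equivariant vector bundle $\cE$ with $H^1(X,\cE)=0$. The module $M$ is a Hecke stable lattice in $\Hom_J(\Lambda,\cM)$, and it is free over $\O[\Delta]$.
\end{prop}

\begin{proof}
Let $\Xi$ be any $K$-stable lattice in $\sigma$. The sections of $\cE_E=\mathcal{H}om_K(\sigma,f_*\omega^k_E)$ on $X_E$ are the $E$-rational elements of $\Hom_K(\sigma,\cM)$. Let $\cE'$ be the image of
\begin{equation}\label{eq:average}
p^{-n}\sum_{\gamma\in K/K_n}\gamma:\ f_*\omega^k\otimes_\O\Hom_\O(\Xi,\O)\longrightarrow\cE_E,
\end{equation}
and let $\cE(\Xi)$ be its double dual. As $X$ is a regular surface, $\cE(\Xi)$ is a vector bundle and $\cE(\Xi)/\cE'$ has finite support. The functor $H^1(X,-)$ is right exact, so Lemma \ref{lem:vanish} gives $H^1(X,\cE(\Xi))=0$.

On completions at $\infty$, the image of \eqref{eq:average} is the image of $\O[[q^{1/p^n}]]\otimes\Hom(\Xi,\O)$ under averaging over $N_0$. Averaging sends $q^r\otimes\mu$ to $q^r\otimes(\mu\circ\mathrm{pr}_r)$, where $\mathrm{pr}_r$ is the projection onto $\sigma[r]$. Since $\Xi[r]$ is saturated in $\Xi$, the completed stalk of $\cE'$ is
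\[
\prod_{r\in p^{-n}\Z_{\ge0}}q^r\,\Hom_\O(\Xi[r],\O).
\]
This is free over $\O[[q]]$, so it is also the completed stalk of $\cE(\Xi)$. As $X_\F$ is irreducible, a section $F$ of $\cE_E$ extends to $\cE(\Xi)$ if and only if $a_r(F(v))\in\O$ for all $r$ and $v\in\Xi[r]$. In cases (i)--(iii) we may thus take $\cE=\cE(\Theta)$.

In case (iv), let $g:Z=Y/I\to X$ be the curve with $\Gamma_0(p)$-level structure. Its special fibre has two components $C$ and $C'$, which contain the unramified and the ramified cusp above $\infty$ respectively \cite{DR}. Take
\[
\Xi=\Ind_I^K\Theta=\Theta\oplus\bigoplus_{0\le b<p}n(b)w\Theta.
\]
By Frobenius reciprocity $\cE(\Xi)=g_*\cG$, where $\cG$ is the reflexive sheaf on $Z$ obtained from $\Theta$ by summing over $I/K_n$ in \eqref{eq:average}. The two summands of $\Xi$ correspond to the two cusps. For $v\in\Theta[r]$ put
\[
v'=\sum_{0\le b<p}\e(-rb/p)\,n(b)\,w\,s^{-1}\Lambda(\Pi)v .
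\]
Since $w\Pi=h(p)$, the map $v\mapsto v'$ is a bijection onto the $r/p$-eigenspace of the second summand, and \eqref{eq:fourier} gives $a_{r/p}(F(v'))=s^{-1}a_r(F^*(v))$.

For a section $F$ of $\cG[1/p]$ near the cusps, put $|F|=\sup|a_r(F(v))|$, over all $r$ and $v\in\Theta[r]$. We have shown that $\cG$ is cut out by $|F|\le1$ along $C$ and by $|F^*|\le|s|$ along $C'$. The operator $*$ lies over the Atkin--Lehner automorphism of $Z$, which exchanges $C$ and $C'$. Its square is a unit times a diamond operator, so $|F^{**}|=|F|$. Hence the transform $\cG^*$ of $\cG$ has no $H^1$, and it is cut out by $|F|\le|s|$ along $C$ and by $|F^*|\le1$ along $C'$. As $|s|\le1$, the double dual of $\cG+\cG^*$ is cut out by $|F|\le1$ and $|F^*|\le1$. It has no $H^1$ by right exactness, and we take $\cE$ to be its direct image.

The diamond operators preserve $\cE$ by construction, and $S_\ell$ is a unit times one of them. From \eqref{eq:fourier} we get
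\begin{equation}\label{eq:hecke}
a_r\big((T_\ell F)(v)\big)=a_{r\ell}\big(F(h(\ell)^{-1}v)\big)+\ell\,a_{r/\ell}\big((S_\ell F)(h(\ell)v)\big),
\end{equation}
and the same formula without the last term for $U_\ell$. These operators commute with $*$, so they preserve $M$.

Finally, take a finite cover of $X$ by $\Delta$-stable affines. Since $\Delta$ acts freely, the \v Cech complex of $\cE$ is a bounded complex of flat $\O[\Delta]$-modules. Its only cohomology is $M$, in degree $0$. So $M$ is flat, and therefore free.
\end{proof}

For $\sigma=\St$ we need a refinement. For $i\geq0$, define $M^{(i)}\supset M$ by relaxing the condition on $a_r(F(v))$ to $a_r(F(v))\in\varpi^{-i}\O$ when $r\in\Z$.

\begin{lemma}\label{lem:layers}
Let $\sigma=\St$. There are integers $k_1\ge k_2\ge\cdots$, independent of $Q$, such that:
\begin{enumerate}
\item $M^{(i)}$ is Hecke stable, and $M^{(i)}/M^{(i-1)}$ embeds Hecke equivariantly in $H^0(X_\F,\omega^{k_i})$;
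\item $M^{(i)}$ is free over $\O[\Delta]$ if $k_i\ge2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Keep $g:Z\to X$ and $C$ as above. The map $F\mapsto pF(u)$ identifies $\cE_E$ with the trace zero part of $g_*\omega^k_E$. The expansion of $pF(u)$ at the ramified cusp is that of $pF(u')$, whose $r$-th coefficient is $a_r(F(v))$ for a generator $v$ of $\Theta[r]$. Let $\cE_i$ be the double dual of the image of $g_*(\omega^k(iC))$ under the projection $1-\frac1{p+1}\tr$.

Over the $p$-adic completion of the ordinary locus we have $g_*\O_Z=\mathcal{A}\times\mathcal{A}'$. Here $\mathcal{A}$ is the structure sheaf and corresponds to $C$, while $\mathcal{A}'$ is finite flat of degree $p$ over $\mathcal{A}$. The second projection identifies the trace zero part with $\mathcal{A}'[1/p]$. It identifies the above image with $(\mathcal{A}'+\varpi^{-i}\mathcal{A})\otimes\omega^k$, which is locally free. Looking at $\infty$, we get $\cE_0=\cE$ and $H^0(X,\cE_i)=M^{(i)}$.

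The quotient $\cE_i/\cE_{i-1}$ has no sections with finite support, so it is a line bundle on $X_\F$. Multiplication by $\varpi^i$ identifies it with $\omega^k$ on the ordinary locus. By Serre--Tate theory, the completions of $(Z\to X,C)$ at all supersingular geometric points are isomorphic, for all $Q$. Our construction commutes with flat base change, so the identification has the same order of zero or pole at all these points. The Hasse invariant has simple zeros exactly there, and hence $\cE_i/\cE_{i-1}\cong\omega^{k_i}$ with $k_i\equiv k\bmod p-1$ independent of $Q$. Multiplication by $\varpi$ embeds each quotient in the previous one, so $k_{i+1}\le k_i$.

The resulting embedding of $M^{(i)}/M^{(i-1)}$ commutes with the diamond operators. It sends $F$ to the form with expansion $p\varpi^i\sum_{r\in\Z}a_r(F(u'))q^r$, so (1) follows from \eqref{eq:hecke}. As $H^1(X_\F,\omega^{m})=0$ for $m\ge2$, we have $H^1(X,\cE_i)=0$ if $k_i\ge2$. This gives (2) as before.
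\end{proof}

\subsection{Hecke algebras}
In the rest of this section $\rbar$ is semisimple. Choose an imaginary quadratic field $L$ in which $p$ is inert if $\rbar$ is absolutely irreducible, and split otherwise. By \cite[Lemma 4.1.1]{CHT} there is a character $\chi:G_L\to\F^\times$ such that $\rhobar=\Ind_{G_L}^{G_\Q}\chi$ restricts to $\rbar$ at $p$, and such that $\chi$ is ramified at exactly one of the two places above some auxiliary split prime. Then $\rhobar$ is odd and modular, and it is absolutely irreducible on $G_{\Q(\zeta_p)}$.

Let $S$ consist of $p$, a prime $\ell_0$ as above, and the primes where $\rhobar$ ramifies. After twisting the local problem by an unramified character congruent to $1$, we may assume that $\psi$ extends to $G_{\Q,S}$, that $\psi\varepsilon$ lifts $\det\rhobar$, and that $\psi$ has order prime to $p$ on inertia away from $p$. Put
\[
N=\prod_{\ell\in S\setminus\{p\}}\ell^{\,2+\mathrm{sw}_\ell(\rhobar)},
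\]
where $\mathrm{sw}$ is the Swan conductor. Let $Q$ be a product of Taylor--Wiles primes. Thus each $\ell\mid Q$ is $1$ modulo $p$, and $\rhobar(\Frob_\ell)$ has distinct eigenvalues, of which we choose one, $\alpha_\ell$. Let $R_Q$ be the universal ring for deformations of $\rhobar$ with determinant $\psi\varepsilon$ which are unramified outside $pNQ$ and define points of $R(\sigma)$. Let $\m$ be the ideal of the Hecke algebra generated by
\begin{gather*}
\varpi,\qquad U_\ell\quad(\ell\mid N),\qquad U_\ell-\alpha_\ell\quad(\ell\mid Q),\\
T_\ell-\tr\rhobar(\Frob_\ell),\quad \ell S_\ell-\det\rhobar(\Frob_\ell)\qquad(\ell\nmid pNQ).
\end{gather*}

Only cuspidal automorphic representations $\pi$ contribute to $M_\m\otimes\bE$, and each contributes a single line $\bE F_\pi$. At $p$, this is multiplicity one for the type. At $\ell\mid N$, the exponent of $\ell$ in $N$ exceeds the conductor of $\pi_\ell$ by $\dim\rho_\pi^{I_\ell}$, so $U_\ell$ has the simple eigenvalue $0$ and its other eigenvalues are units. At $\ell\mid Q$ it is the usual property of Taylor--Wiles primes. See \cite[\S\S4.2--4.3]{DDT} for these two points. Conversely, every $\pi$ whose Galois representation is a point of $R_1$ contributes.

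We have $\det\rho_\pi=\psi\varepsilon\delta_\pi$ for a character $\delta_\pi$ of $\Delta$. By local-global compatibility \cite{Sai}, the twist $\rho'_\pi=\rho_\pi\otimes\delta_\pi^{-1/2}$ is a point of $R_Q$. Let $\T_Q\subset\prod_\pi\bE$ be the $\O$-algebra generated by the eigenvalues of all the above operators. As usual it is the image of $R_Q$: at $\ell\mid Q$ the universal deformation is a sum of two characters, which recover the diamond operators and $U_\ell$. Let $\T_Q^+$ be generated over $\T_Q$ by the values of $\z$ at the $\WD(\rho'_\pi|_{\GQp})$.

\begin{prop}\label{prop:dual}
There is an isomorphism of $\T_Q$-modules $\Hom_\O(M_\m,\O)\cong\T_Q^+$. If $\sigma=\St$, it identifies $\Hom_\O(M^{(i)}_\m,\O)$ with $\T_Q+\varpi^i\T_Q^+$. The ring $\T_Q^+$ is free over $\O[\Delta]$, and its ring of $\Delta$-coinvariants is $\T_1^+$.
\end{prop}

\begin{proof}
By the definition of $M$, the dual of $M_\m$ is spanned by the functionals $a_r(F(v))$, together with the $a_r(F^*(v))$ in case (iv). The functional $a_1$ is a Whittaker functional on the finite part of $\pi$, so it is a product of local ones. By \eqref{eq:fourier} and Proposition \ref{prop:lattice} we can normalize $F_\pi$ so that
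\[
a_{p^jm}(F_\pi(v))=t_m(\pi)\,\tilde c_{j,h(m)v}(\pi_p)\qquad(p\nmid m,\ v\in\Theta[p^jm]),
\]
where $t_m\in\T_Q$ is the $m$-th Hecke operator. Now $\pi_p$ is the twist of some $\pi'_p\in\Omega$ by the unramified character with value $x_\pi=\delta_\pi^{1/2}(\Frob_p)$ at $p$. So $\tilde c_{j,v}(\pi_p)=x_\pi^{j-j_0}\tilde c_{j,v}(\pi'_p)$, and $(x_\pi)_\pi$ is a unit of $\T_Q$.

Evaluation at the $F_\pi$ therefore identifies the dual of $M_\m$ with the $\T_Q$-module generated by the $\tilde c_{j,v}(\pi'_p)$. This is $\T_Q^+$ in cases (i)--(iii). In case (iv) we have $F_\pi^*=\pm x_\pi^{-1}F_\pi$, where the sign distinguishes the two members of $\Omega$. This sign is an additional generator, and we again get $\T_Q^+$ because $p$ is odd. For $M^{(i)}$, the generator $1$ with $j=-1$ is unchanged, and those with $j\geq0$ are multiplied by $\varpi^i$.

Freeness now follows from Proposition \ref{prop:free}. The coinvariants are thus $\O$-flat, so they are the image of $\T_Q^+$ in the product over the $\pi$ with $\delta_\pi=1$. These $\pi$ are unramified at $Q$, so the image is $\T_1^+$.
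\end{proof}

\subsection{Patching}
Let $\mathfrak{i}\subset R(\sigma)$ be generated by the entries of $r(g)-1$, where $r$ is the universal lift and $g$ runs over inertia.

\begin{prop}\label{prop:ss}
Suppose that $\rbar$ is semisimple.
\begin{enumerate}
\item $R^+(\sigma)$ is a maximal Cohen--Macaulay $R(\sigma)$-module.
\item If $\sigma=\St$, there are $i_0,e\geq0$ such that $R(\sigma)+\varpi^{i_0}R^+(\sigma)$ is maximal Cohen--Macaulay and $\mathfrak{i}^e\varpi^{i_0}R^+(\sigma)\subset R(\sigma)$.
\end{enumerate}
\end{prop}

\begin{proof}
For $\ell\mid N$, let $R_\ell^\Box$ be the framed deformation ring of $\rhobar|_{G_{\Q_\ell}}$ with determinant $\psi\varepsilon$. It is a reduced $\O$-flat complete intersection of dimension $4$ \cite[Theorem 2.5]{Sho}. By \cite[Proposition 3.2.5]{Kis09a} there are an integer $t$ and, for every $m$, a product $Q_m$ of $t$ Taylor--Wiles primes congruent to $1$ modulo $p^m$, such that the $S$-framed ring $R_{Q_m}[[z]]$ is a quotient of
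\[
R_\infty=\Big(R(\sigma)\,\hat\otimes\,\hat{\bigotimes}_{\ell\mid N}R^\Box_\ell\Big)[[x_1,\dots,x_{t+|S|-2}]].
\]
Here $z$ stands for $4|S|-1$ variables. The ring $R_\infty$ is reduced and faithfully flat over $R(\sigma)$. It is equidimensional, of the same dimension as $S_\infty=\O[[y_1,\dots,y_t,z]]$. Its irreducible components correspond to tuples of components of the local rings \cite[Lemma 3.3]{BLGHT}.

Put $R_\infty^+=R^+(\sigma)\otimes_{R(\sigma)}R_\infty$. The values of $\z$ do not depend on the framing, so the surjection $R_\infty\to\T_{Q_m}[[z]]$ extends to a surjection $R_\infty^+\to\T_{Q_m}^+[[z]]$. By Proposition \ref{prop:dual}, the usual compactness argument \cite[Proposition 3.3.1]{Kis09a} applies to these quotients. Along a subsequence they converge to a quotient $\T_\infty$ of $R_\infty^+$. There is a map $S_\infty\to R_\infty$ for which $\T_\infty$ is finite free over $S_\infty$, and $\T_\infty/(y,z)=\T_1^+$. So $\T_\infty$ is maximal Cohen--Macaulay over $R_\infty$, and its support is a union of components.

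Choose any component of $R_\infty$. By the main theorem of \cite{EGPZ}, there is a characteristic zero point of $R_1$ lying on the corresponding local components. It is modular by \cite{Tun}, so it gives a point of $\T_1^+$. The local components of a cuspidal representation are generic, so $R_\infty[1/p]$ is regular at this point \cite[Proposition 1.2.2, Theorem 1.2.7]{All}. The point therefore lies only on the chosen component, which must be in the support of $\T_\infty$. Since $R_\infty^+\subset R_\infty[1/p]$ is reduced, we conclude that $\T_\infty=R^+_\infty$. Faithful flatness gives (1).

For (2), choose $i_1$ with $\varpi^{i_1}R^+(\sigma)\subset R(\sigma)$, so that $\varpi^{i_1}\T_Q^+\subset\T_Q$ for all $Q$. Let $i_0$ be the largest $i\le i_1$ with $k_i\ge2$, or $0$ if there is none. Write $L_{Q,i}=\T_Q+\varpi^i\T_Q^+$. By Lemma \ref{lem:layers} and Proposition \ref{prop:dual}, $L_{Q,i_0}$ is free over $\O[\Delta]$. We patch these modules too, together with the inclusions $\varpi^{i_0}\T_Q^+\subset L_{Q,i_0}\subset\T_Q^+$. The limit is free over $S_\infty$. It maps onto $R_\infty+\varpi^{i_0}R_\infty^+$ with kernel killed by $\varpi^{i_0}$, hence isomorphically. This gives the first assertion.

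For $i_0<i\le i_1$, the module $L_{Q,i-1}/L_{Q,i}$ is dual to a non-Eisenstein Hecke submodule of $H^0(X_\F,\omega^{k_i})$, and $k_i\le1$. It vanishes if $k_i\le0$. If $k_i=1$, the Galois representation with values in its Hecke algebra is unramified at $p$, by \cite{CS} and the absolute irreducibility of $\rhobar$. In either case $\mathfrak{i}$ kills $(L_{Q,i-1}/L_{Q,i})[[z]]$. Thus $\mathfrak{i}^e\varpi^{i_0}\T_Q^+[[z]]\subset\T_Q[[z]]$ with $e=i_1-i_0$. The inclusion passes to the limit, as $R_\infty$ is closed in $R_\infty^+$, and it descends to $R(\sigma)$ by faithful flatness.
\end{proof}

\section{Main results}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Part (1) is Proposition \ref{prop:ss}(1) if $\rbar$ is semisimple. Otherwise it follows from that case by Lemma \ref{lem:graded}, applied to $A^+$. Part (2) is a special case of (1).

Now let $\sigma=\St$ and let $\rbar$ be ramified. If $\rbar$ is semisimple, then $\mathfrak{i}$ is the unit ideal and we conclude by Proposition \ref{prop:ss}(2). Otherwise, in Lemma \ref{lem:graded} take $g_1$ in inertia with $\rbar(g_1)\ne1$. Some entry $b\in A$ of $r(g_1)-1$ is then a unit at $x$, and it is homogeneous. Take $i_0$ and $e$ as in Proposition \ref{prop:ss}(2) for $\rbar_0$, and put $A'=A+\varpi^{i_0}A^+$. At $x_0$, the graded module $A'$ is Cohen--Macaulay and the graded module $b^e(A'/A)$ is zero. So the same holds at $x$. Hence $\hat A_x=\hat A'_x$ is Cohen--Macaulay.
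\end{proof}

We turn to the global statement. Let $F$ be a totally real field in which $p$ splits completely, and let $S$ be a finite set of finite places containing those above $p$. Fix $\rhobar:G_{F,S}\to\GL_2(\F)$ and a lift $\psi\varepsilon$ of its determinant. For $v\mid p$, fix a $p$-adic Hodge type compatible with $\psi$, and let $R_v=R(\sigma_v)\neq0$ be the associated potentially semi-stable or potentially crystalline ring. Let $B_v$ be $R^+(\sigma_v)$, or one of the rings in parts (2) and (3) of Theorem \ref{thm:local}. For the other $v\in S$, let $B_v=R_v$ be the framed deformation ring with determinant $\psi\varepsilon$. Write $R^{\mathrm{loc}}$ and $B^{\mathrm{loc}}$ for the completed tensor products of the $R_v$ and of the $B_v$.

Let $R$ be the universal ring for deformations of $\rhobar$ with determinant $\psi\varepsilon$ and local conditions $R_v$. A basis of the universal deformation makes $R$ an $R^{\mathrm{loc}}$-algebra, and we put $R_B=R\otimes_{R^{\mathrm{loc}}}B^{\mathrm{loc}}$. Let $\pi$ run over the regular algebraic cuspidal representations of $\GL_2(\mathbb{A}_F)$ whose Galois representations are points of $R_B$. Let $\T_B\subset\prod_\pi\bE$ be the $\O$-algebra generated by the Hecke eigenvalues outside $S$, and by the values of $\z$ at those $v\mid p$ where $B_v=R^+(\sigma_v)$.

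\begin{thm}\label{thm:global}
Suppose that $p>2$, that $\rhobar$ is modular, and that $\rhobar|_{G_{F(\zeta_p)}}$ is absolutely irreducible. Then the natural map $R_B\to\T_B$ is an isomorphism. In particular $R_B$ is reduced, and finite free over $\O$.
\end{thm}

\begin{proof}
We argue as in \cite[\S5]{Sno} and \cite[\S8]{HP}. The map is surjective, since $R$ is generated by traces. The ring $R$, and hence $R_B$, is finite over $\O$ by \cite{EGPZ}. The case excluded there for $p=5$ cannot occur, because $[F(\zeta_5):F]=4$.

By \cite[Proposition 4.1.5]{Kis07}, the $S$-framed ring $R[[z_1,\dots,z_{4|S|-1}]]$ is the quotient of some $R^{\mathrm{loc}}[[x_1,\dots,x_g]]$ by at most $g+[F:\Q]-|S|+1$ elements. Hence $R_B$ is the quotient of $B^{\mathrm{loc}}[[x_1,\dots,x_g]]$ by at most $g+[F:\Q]+3|S|$ elements. By Theorem \ref{thm:local} and \cite[Theorem 2.5]{Sho}, this last ring is Cohen--Macaulay of dimension $g+[F:\Q]+3|S|+1$. As $R_B/\varpi$ is artinian, these elements and $\varpi$ form a system of parameters, and thus a regular sequence. So $R_B$ is $\O$-flat.

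It remains to see that $R_B[1/p]$, which is a direct factor of $R[1/p]$, is reduced and has only automorphic points. Every point $\rho$ is automorphic by \cite[Theorem 4.7]{Tun}. The tangent space at $\rho$ lies in the subspace of $H^1(G_{F,S},\ad^0\rho)$ of classes which are de Rham above $p$. By local-global compatibility \cite{Ski}, $\rho$ is generic at every place, so this subspace is $H^1_f(F,\ad^0\rho)$; see \cite[\S1]{All}. By \cite[\S5]{NT}, this group vanishes unless $\rho$ is induced from a quadratic subextension of $F(\zeta_{p^\infty})/F$, and our hypothesis excludes that.
\end{proof}

Over $\Q$, every odd absolutely irreducible $\rhobar$ is modular \cite{KW}. So Theorem \ref{thm:global} contains Theorem B.

\end{document}
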